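\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Configuration sets of smooth images of fractal sets]{Interior points of configuration sets for smooth images of fractal sets}
\author{Claude}
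\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost every small $C^\infty$ perturbation $f$ of the identity carries a given Borel set $E\subset\R^d$ to a set for which no analytic configuration problem is exceptional. Simultaneously for all real-analytic maps $\Phi:(\R^d)^k\to\R^m$, the set $\Phi(f(E)^k)$ has at least the dimension predicted by counting parameters, and it has non-empty interior when $\dim_H E$ exceeds an explicit threshold. Both statements are optimal when the Hausdorff and packing dimensions of $E$ agree. For instance, the distance set of $f(E)$ contains an interval if $\dim_H E>1/2$, and $f(A)-f(B)$ has interior points if $\dim_H A+\dim_H B>d$. No self-similarity or regularity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

We determine when the configurations of a fractal set fill an open set, once the set has been put in general position by a small smooth change of coordinates. A configuration problem is given by a real-analytic map $\Phi:(\R^d)^k\to\R^m$, such as the squared distance between two points or the volume of a simplex. For $I\subset[k]=\{1,\dots,k\}$, let $\rho_I$ be the maximal rank of the derivative of $\Phi$ with respect to the points $z_i$, $i\in I$. If these points move freely and the others stay in a set of dimension $s$, the values of $\Phi$ depend on $\rho_I+(k-|I|)s$ parameters. We therefore put
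\[
e(\Phi,s)=\min_{I\subset[k]}\bigl(\rho_I+(k-|I|)s\bigr),\qquad
s_c(\Phi)=\max_{I\subsetneq[k]}\frac{m-\rho_I}{k-|I|}.
\]
In its simplest form, our result says that this count is the only obstruction.

\begin{theorem}\label{thm:main0}
Every $C^\infty$ neighbourhood of the identity of $\R^d$ carries a probability measure on diffeomorphisms with the following property. Let $E\subset\R^d$ be a Borel set with $s=\dim_H E>0$. For almost every $f$, and simultaneously for all $k,m\ge1$ and all real-analytic $\Phi:(\R^d)^k\to\R^m$:
\begin{itemize}
\item[(a)] if $\rho_{[k]}=m$ and $s>s_c(\Phi)$, then $\Phi(f(E)^k)$ has non-empty interior;
\item[(b)] $\dim_H\Phi(f(E)^k)\ge e(\Phi,s)$.
\end{itemize}
If the packing dimension of $E$ is also $s$, then equality holds in {\rm(b)}. In that case $\Phi(f(E)^k)$ has Lebesgue measure zero whenever $\rho_{[k]}<m$ or $s<s_c(\Phi)$.
\end{theorem}

\begin{corollary}\label{cor:list}
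For almost every $f$, the set $F=f(E)$ has the following properties.
\begin{enumerate}
\item If $s>1/2$, its distance set contains an interval.
\item If $s>1$, its pinned distance set from every point contains an interval. If $s>m$, its orthogonal projection to every $m$-plane has interior points.
\item If $s>1/k$, then $P(F^k)$ contains an interval for every real-valued analytic function $P$ that depends on all of its $k$ arguments.
\item If $2\le k\le d+1$ and $s>(k-1)/2$, the vectors of side lengths of the simplices with $k$ vertices in $F$ fill an open set.
\item If $k\ge3$ and $s>d-(d+1)/k$, then $F$ contains a homothetic copy of every configuration in some non-empty open subset of $(\R^d)^k$.
\end{enumerate}
Moreover, if $A,B\subset\R^d$ are Borel sets with $\dim_HA+\dim_HB>d$, then $f(A)-f(B)$ has non-empty interior for almost every $f$.
\end{corollary}

For a fixed set, the parameter count is far from the truth. Falconer \cite{Fa} found sets of dimension $d/2$ whose distance set is null. A proof that any larger dimension gives positive measure has been announced in \cite{OAI}. For an interval of distances the classical sufficient condition is $\dim_HE>(d+1)/2$, due to Mattila and Sj\"olin \cite{MS}; see \cite{GIT,GPPP} for other configurations. Averaging over linear maps does not restore the count either. Almost every projection to an $m$-plane has interior points above dimension $2m$ \cite{FO,PS}, and above $m+1$ given a Kakeya maximal estimate \cite{Kak}, but some planar sets of dimension $2$ have no projection containing an interval \cite{Ma2}.

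The main settings in which the count was known to be right both rely on self-similarity. The first is that of regular Cantor sets. Palis conjectured that the arithmetic difference of a generic pair on the line either is null or contains an interval. Moreira and Yoccoz \cite{MY} proved this, the two cases being separated by the value $1$ of the sum of the dimensions. The second is fractal percolation. After work of Rams and Simon \cite{RS} and of Peres and Rams \cite{PR}, Shmerkin and Suomala \cite{SS1,SS2} found its thresholds for many algebraic configurations, among them those in (1) and (5). For arbitrary sets, random maps were known to preserve dimension \cite{HK} and to create Fourier decay \cite{Ek}.

This leaves the question of whether self-similarity is needed at all: do Palis' dichotomy and the percolation thresholds hold for a typical smooth image of \emph{every} set? We do not know a place where it is asked in this generality. Theorem \ref{thm:main0} answers it affirmatively for sets whose two dimensions agree, and gives the existence of interior points for all Borel sets. It applies in particular to non-conformal regular Cantor sets in any dimension. It also applies to those of class $C^1$, although $C^1$-generic pairs on the line have nowhere dense difference \cite{Mo}.

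The same proof produces stable intersections without any dynamics, at the price of a loss of derivatives. Some loss is unavoidable (Remark \ref{rem:loss}).

\begin{theorem}\label{thm:stable}
Let $A,B\subset\R^d$ be Borel sets with $\dim_HA+\dim_HB>d$, and let $r\ge1$ be an integer. There is an integer $R$, depending only on $d$, $r$ and the sum of the dimensions, with the following property. Arbitrarily $C^r$-close to the identity there is a diffeomorphism $f$ such that, for some $y\in\R^d$,
\[
g(f(A))\cap(f(B)+y)\neq\emptyset
\]
for all maps $g$ sufficiently $C^R$-close to the identity.
\end{theorem}

The regularity classes in Theorem \ref{thm:main0} cannot be made equal. Let $E\subset[0,1]$ consist of the numbers with digits $0,1,2$ in base $6$. Then $\dim_HE>1/2$ and $E+E$ is null, so $\Phi(z_1,z_2)=f^{-1}(z_1)+f^{-1}(z_2)$ violates (a). Hence one can neither allow all smooth $\Phi$ nor take $f$ to be an analytic diffeomorphism. We make no claim about interior points when $s=s_c(\Phi)$. Unlike \cite{SS2}, we obtain an open set of patterns and not all of them.

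The scheme of the proof is due to Moreira and Yoccoz \cite{MY}; see \cite{AMZ} for its version with local translations of the plane. A Marstrand-type estimate gives each target many chances of being hit, independent local perturbations make failure exponentially unlikely, and a union bound handles a net of targets. In those papers self-similarity carries the argument through all scales. Here we add a new random layer at each scale of a rapidly decreasing sequence and follow a martingale of densities, as in \cite{PR,SS1,SS2}. The new difficulty is that, for a general set, one small cube can carry too much of the density for concentration to hold. We therefore keep only the largest part of the density that puts a small load on every cube. This part is a self-bounding function of the perturbation, and the discarded part is controlled by a second moment. The rank formula for $e(\Phi,s)$ goes back to the projection theorem of L\'opez and Moreira \cite{LM}. A union bound over families of maps with small entropy is also used in \cite{SY}.

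Section \ref{sec:prel} collects the definitions and reduces all our results to Theorem \ref{thm:main2}. Section \ref{sec:rand} constructs the random perturbations. In Section \ref{sec:proof} we deduce Theorem \ref{thm:main2} from Propositions \ref{prop:start} and \ref{prop:step}, which are proved in Sections \ref{sec:start} and \ref{sec:step}.

\section{Notation and preliminaries}\label{sec:prel}

\subsection{Notations}

\begin{itemize}
\item A point of $(\R^d)^k$ is written $z=(z_1,\dots,z_k)$. It has $dk$ real \emph{coordinates}. For $f:\R^d\to\R^d$ we put $\ff(x)=(f(x_1),\dots,f(x_k))$.
\item $\|\cdot\|$ is the uniform norm. The $C^l$ norm is the maximum of the uniform norms of the derivatives of order at most $l$. Balls $B(x,r)$ are closed.
\item An \emph{$s$-Frostman measure} is a compactly supported probability measure $\mu$ with $\mu(B(x,r))\le Cr^s$ for all $x,r$. A Borel set of Hausdorff dimension larger than $s$ contains the support of such a measure \cite{Ma1}.
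\item A non-empty set $E$ has \emph{dimension at least $s$ everywhere} if $\dim_H(E\cap V)\ge s$ for all open $V$ meeting $E$. The support of an $s$-Frostman measure has this property.
\item $C$ is a positive constant that may change from line to line. It depends only on data that have already been fixed.
\end{itemize}

We use the standard properties of the packing dimension $\dim_P$ and of the upper box dimension $\overline{\dim}_B$, including $\dim_H(A\times B)\le\dim_HA+\overline{\dim}_BB$; see \cite{Ma1}.

\subsection{The expected dimension}

Let $U\subset(\R^d)^k$ be open and connected, and let $\Phi:U\to\R^m$ be analytic. Write $D_I\Phi$ for the derivative with respect to $(z_i)_{i\in I}$, $\rho_I(z)$ for its rank at $z$, and $\rho_I=\max_z\rho_I(z)$.

\begin{definition}
Let $\mathbf s=(s_1,\dots,s_k)$ have positive entries. We put
\[
e(\Phi,\mathbf s)=\min_{I\subset[k]}\Bigl(\rho_I+\sum_{i\notin I}s_i\Bigr).
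\]
The map $\Phi$ is \emph{supercritical for $\mathbf s$ at $z$} if
\begin{equation}\label{eq:super}
\rho_{[k]}(z)=m\quad\text{and}\quad\rho_I(z)+\sum_{i\notin I}s_i>m\ \text{ for all }I\subsetneq[k].
\end{equation}
It is \emph{supercritical for $\mathbf s$} if \eqref{eq:super} holds with $\rho_I$ in place of $\rho_I(z)$.
\end{definition}

When all $s_i$ equal $s$, the last condition says that $\rho_{[k]}=m$ and $s>s_c(\Phi)$.

\begin{proposition}\label{prop:upper}
If $\dim_PA_i\le s_i$ for all $i$, then $\dim_P\Phi(U\cap\prod A_i)\le e(\Phi,\mathbf s)$.
\end{proposition}

\begin{proof}
We use Yomdin's quantitative Sard theorem \cite{Yo}: if a $C^l$ map from a ball of $\R^p$ to $\R^m$ has rank at most $\rho$ everywhere, then for $0<\delta<1$ its image is covered by $C\delta^{-\rho-p/l}$ balls of radius $\delta$. Here $C$ depends only on $p,m,l$, the radius of the ball and a bound for the $C^l$ norm.

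Fix $I$ and $\ve>0$. The set $U\cap\prod A_i$ is covered by countably many products $K\times A$ with compact convex hull in $U$, where $K$ is a ball in the variables $(z_i)_{i\in I}$ and $\overline{\dim}_BA<\sum_{i\notin I}s_i+\ve$. Apply Yomdin's theorem, with $l$ large, to $\Phi(\cdot,a)$ for $a$ in a $\delta$-net of $A$. Since $\Phi$ is Lipschitz on $K\times A$, we get $\overline{\dim}_B\Phi(K\times A)\le\rho_I+\sum_{i\notin I}s_i+2\ve$.
\end{proof}

\begin{example}\label{ex}
In these computations $l=k-|I|$.

(i) For $k=1$ and $\Phi$ of rank $m$ we have $s_c(\Phi)=m$. If $m=1$ and $\Phi$ depends on all its arguments, then $\rho_I=1$ for $I\ne\emptyset$, so $s_c(\Phi)=1/k$.

(ii) Let $2\le k\le d+1$ and $\Phi=(|z_a-z_b|^2)_{a<b}$, so that $m=\binom k2$. At an affinely independent configuration, the edges from one vertex have independent directions. Moving the vertices of $I$ one after the other, we can thus vary independently all the edges that touch $I$. Hence $m-\rho_I=\binom l2$ and $s_c(\Phi)=(k-1)/2$.

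(iii) Let $k\ge3$, let $\ell$ be the first coordinate on $\R^d$, and let $U=\{\ell(z_2)>\ell(z_1)\}$. Let $\Phi$ list the vectors $(z_i-z_1)/\ell(z_2-z_1)$, $i\ge2$, omitting the one constant coordinate. This is a submersion with $m=dk-d-1$, whose fibres are the homothety classes. The kernel of $D\Phi(z)$ consists of the vectors $(az_i+b)_i$ with $a\in\R$, $b\in\R^d$. Hence $\rho_I=m$ for $l=1$ and $\rho_I=d(k-l)$ for $l\ge2$. This gives $s_c(\Phi)=d-(d+1)/k$.

(iv) The map $z_1-z_2$ is supercritical for $(s_1,s_2)$ exactly when $s_1+s_2>d$.
\end{example}

\subsection{Transversal families}

\begin{definition}\label{def:trans}
Let $U\subset(\R^d)^k$ be a product of $dk$ bounded open intervals, and let $\gamma>0$, $M\ge1$. A family $\cK$ of maps $U\to\R^m$, all of $C^2$ norm at most $M$, is \emph{$(\mathbf s,\gamma)$-transversal} if for each permutation $\pi$ of $[k]$ there is a set $S_\pi$ of $m$ coordinates such that:
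\begin{itemize}
\item[(T1)] $|\Phi(z)-\Phi(z')|\ge|z-z'|/M$ whenever $\Phi\in\cK$ and $z,z'\in U$ differ only in coordinates of $S_\pi$;
\item[(T2)] $\sum_{l=t}^k\bigl(s_{\pi(l)}-m^\pi_{\pi(l)}\bigr)\ge\gamma$ for $1\le t\le k$, where $m_i^\pi$ is the number of coordinates of $z_i$ that belong to $S_\pi$.
\end{itemize}
\end{definition}

Taking $t=k$ shows that $s_i\ge\gamma$ for all $i$.

Let $N(\cK,\delta)$ be the least cardinality of a $\delta$-dense subset of $\cK$ in the uniform norm. For $\lambda\in\{2,3,\dots\}\cup\{\infty\}$, we call $\cK$ \emph{$\lambda$-small} if, for $0<\delta<1/2$,
\[
\log N(\cK,\delta)\le
\begin{cases}
C(\log(1/\delta))^C&\text{if }\lambda=\infty,\\
C\delta^{-\kappa},\quad\kappa=\dfrac{\gamma}{20(m+2)^2\lambda^5},&\text{if }\lambda<\infty.
\end{cases}
\]
We recall two bounds from \cite{KT}. A family of maps that extend holomorphically, with a common bound, to a fixed complex neighbourhood of $\overline U$ satisfies $\log N\le C(\log(1/\delta))^{dk+1}$. A bounded family of $C^R$ maps on a box of $\R^d$ satisfies $\log N\le C\delta^{-d/R}$.

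\subsection{Concentration inequalities}

Let $Z$ be a function of finitely many independent random variables $\omega_q$. We use the following two results, valid for all $t>0$.

If changing $\omega_q$ alone changes $Z$ by at most $c_q$, then McDiarmid's inequality \cite{Mc} gives
\begin{equation}\label{eq:mcd}
\bP(Z\le\bE Z-t)\le\exp\Bigl(-2t^2\Big/\sum c_q^2\Bigr).
\end{equation}

Suppose instead that $Z\ge0$ and that there are functions $Z_q$, not depending on $\omega_q$, with $0\le Z-Z_q\le1$ and $\sum_q(Z-Z_q)\le kZ$. Such a $Z$ is called self-bounding. McDiarmid and Reed \cite{MR} (see also \cite{BLM}) proved that
\begin{equation}\label{eq:mr}
\bP(Z\le\bE Z-t)\le\exp\Bigl(-\frac{t^2}{2k\,\bE Z+2t/3}\Bigr).
\end{equation}

\subsection{Main theorems}

For each $\lambda\in\{2,3,\dots\}\cup\{\infty\}$ we construct in Section \ref{sec:rand} a random map $h:\R^d\to\R^d$, which we say has \emph{order} $\lambda$. It is of class $C^l$ for all $l<\lambda$, with deterministic bounds on these norms, and any finitely many of the bounds can be made as small as we wish. Its law does not depend on the sets under study. Everything will follow from the next statement.

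\begin{theorem}\label{thm:main2}
For $i\in[k]$ let $\mu_i$ be an $s_i$-Frostman measure with support $X_i$, and put $X=\prod X_i$. Let $\cK$ be a $\lambda$-small $(\mathbf s,\gamma)$-transversal family on $U$, where $\lambda\ge\lambda_0:=8(dk+m+1)/\gamma$. Let $f=f_0+h$, with $f_0:\R^d\to\R^d$ continuous and $h$ of order $\lambda$.

Almost surely on the event $\ff(X)\subset U$, there is $\ve>0$ such that every $\Phi\in\cK$ admits $y\in\R^m$ with
\[
B(y,\ve)\subset\Psi(\ff(X))\quad\text{for all }\Psi\in\cK\text{ with }\|\Psi-\Phi\|\le\ve .
\]
\end{theorem}

For fixed $\ve$ the conclusion is a closed condition on those $f$ with $\ff(X)\subset U$, so this event is Borel. Assuming Theorem \ref{thm:main2}, we prove the general form of our result.

\begin{theorem}\label{thm:main}
For $i\in[k]$ let $E_i\subset\R^d$ be a Borel set of dimension at least $s_i>0$ everywhere. Let $f=f_0+h$, with $f_0\in C^\infty(\R^d,\R^d)$ and $h$ of order $\infty$. Almost surely, the following holds for every $m$, every connected open set $U$ meeting $\prod f(E_i)$ and every analytic $\Phi:U\to\R^m$. With $\Delta=\Phi(U\cap\prod f(E_i))$:
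\begin{itemize}
\item[(a)] if $\Phi$ is supercritical for $\mathbf s$, then $\Delta$ has non-empty interior;
\item[(b)] $\dim_H\Delta\ge e(\Phi,\mathbf s)$.
\end{itemize}
\end{theorem}

Since $f_0$ is arbitrary, these properties are prevalent in the sense of \cite{HSY}.

\begin{proof}
\emph{Step 1. Almost surely, $\Delta$ has interior points whenever $\Phi$ is supercritical for $\mathbf s$ at some $z\in U\cap\prod f(E_i)$.}

For each $i$, each rational ball $V$ whose interior meets $E_i$, and each rational $0<\sigma_i<s_i$, fix a $\sigma_i$-Frostman measure supported in $E_i\cap V$. Consider also all choices of $m$, of a rational box $U'$, of rational $\delta,\gamma,M$, and of sets $S_\pi$ satisfying (T2) for $\boldsymbol\sigma=(\sigma_i)$ and $\gamma$. For each choice, let $\cK$ consist of all maps $U'\to\R^m$ that have $C^2$ norm at most $M$, satisfy (T1), and extend holomorphically, with bound $M$, to the complex $\delta$-neighbourhood of $U'$. These families are $\infty$-small. There are countably many measures and families, so almost surely the conclusion of Theorem \ref{thm:main2} holds for all their combinations.

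Let $\Phi$ be supercritical at $z=\ff(x)$, with $x_i\in E_i$. Choose $\boldsymbol\sigma$ so close to $\mathbf s$ that \eqref{eq:super} holds for $\boldsymbol\sigma$. Given $\pi$, put $I_t=\{\pi(1),\dots,\pi(t)\}$. Select columns of $D\Phi(z)$ successively, so that those selected among the variables in $I_t$ form a basis of the image of $D_{I_t}\Phi(z)$, for every $t$. Let $S_\pi$ be the set of selected coordinates. Then
\[
\sum_{l\ge t}m^\pi_{\pi(l)}=m-\rho_{I_{t-1}}(z)<\sum_{l\ge t}\sigma_{\pi(l)},
\]
so (T2) holds for some rational $\gamma>0$. The selected $m\times m$ minors are non-zero at $z$. Hence the restriction of $\Phi$ to a small rational box $U'\subset U$ containing $z$ belongs to one of our families. Finally, choose rational balls $V_i$ around $x_i$ with $\prod f(V_i)\subset U'$, and apply Theorem \ref{thm:main2} to the corresponding measures.

\emph{Step 2. Almost surely, for every $i$ and every connected open $V\subset\R^d$ meeting $f(E_i)$, no non-zero analytic function on $V$ vanishes on $V\cap f(E_i)$.}

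Fix $l>1/s_i$, and assume the conclusion of Step 1 for $l$ copies of $E_i$. Suppose that $G\not\equiv0$ vanishes on $Y=V\cap f(E_i)$. Let $n\ge1$ be its least order of vanishing at a point of $Y$, attained at $u$. Some partial derivative $H$ of $G$ of order $n-1$ has $DH(u)\ne0$, and $H$ vanishes on $Y$. The function $H(z_1)+\dots+H(z_l)$ is supercritical at $(u,\dots,u)$ and vanishes on $Y^l$. This contradicts Step 1.

\emph{Step 3. Proof of {\rm(a)}.}

Let $G$ be the product, over all $I$ with $\rho_I>0$, of the sum of the squares of the minors of $D_I\Phi$ of size $\rho_I$. It is a non-zero analytic function on $U$. Take a product of open balls $\prod V_i\subset U$ with $V_i\cap f(E_i)\neq\emptyset$. By Step 2 there is $z_1\in V_1\cap f(E_1)$ such that $G(z_1,\cdot)\not\equiv0$ on $V_2\times\dots\times V_k$. Repeating this for each variable, we find $z\in U\cap\prod f(E_i)$ with $G(z)\ne0$. Then $\rho_I(z)=\rho_I$ for all $I$, and Step 1 applies.

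\emph{Step 4. Proof of {\rm(b)}.}

For rational $t\in(0,1)$, let $K_t$ be a central Cantor set of dimension $t$ on a line of $\R^d$. Almost surely, (a) holds for all the tuples consisting of $E_1,\dots,E_k$ and finitely many copies of some $K_t$.

Put $e=e(\Phi,\mathbf s)\le m$. We may assume $e>0$. Take a rational $t$ with $1-e/m<t<1$, and define
\[
\Phi'(z,u_1,\dots,u_m)=\Phi(z)+\sum_{a=1}^m\ell(u_a)v_a,
\]
where $\ell$ is the first coordinate on $\R^d$. For generic $v_1,\dots,v_m\in\R^m$, the maximal rank of $\Phi'$ in the variables $(z_i)_{i\in I}$, $(u_a)_{a\in A}$ is $\min(m,\rho_I+|A|)$, for all $I$ and $A$. When this rank is $m$, the inequality required in \eqref{eq:super} is automatic. Otherwise
\[
\rho_I+|A|+\sum_{i\notin I}s_i+(m-|A|)t\ge e+mt>m .
\]
So $\Phi'$ is supercritical for $(\mathbf s,t,\dots,t)$. By (a), $\Delta+B$ has interior points, where $B=\sum_a\ell(f(K_t))v_a$. As $f$ is locally Lipschitz, $\overline{\dim}_BB\le mt$. Therefore $m\le\dim_H(\Delta\times B)\le\dim_H\Delta+mt$. Now let $t$ decrease to $1-e/m$.
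\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main0} and Corollary \ref{cor:list}]
Take $f_0=\mathrm{Id}$ and $h$ small, so that $f$ is a diffeomorphism in the given neighbourhood. For each rational $\sigma\in(0,s)$, choose a compact $E_\sigma\subset E$ of dimension at least $\sigma$ everywhere. Apply Theorem \ref{thm:main} to $k$ copies of $E_\sigma$, for all $k$ and $\sigma$, and let $\sigma$ increase to $s$. This gives (a) and (b). The last assertions of Theorem \ref{thm:main0} follow from Proposition \ref{prop:upper}.

The corollary follows from Example \ref{ex}. For (5), note that $\ell(f(E_\sigma))$ has positive dimension by Theorem \ref{thm:main}(b), so the half-space $U$ of Example \ref{ex}(iii) meets $f(E_\sigma)^k$. For the last statement, apply Theorem \ref{thm:main} to suitable compact subsets of $A$ and $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
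Put $\gamma=(\dim_HA+\dim_HB-d)/2$. Choose Frostman measures supported in $A$ and $B$, with exponents satisfying $s_1+s_2\ge d+\gamma$. Since $s_i\le d$, both exponents are at least $\gamma$. Take $k=2$, $m=d$, an integer $\lambda\ge\max(r+1,\lambda_0)$, and an integer $R\ge\max(2,d/\kappa)$.

On a large box $U$, let $\cK$ consist of the maps $g(z_1)-z_2$ with $\|g-\mathrm{Id}\|_{C^R}\le1/2$. This family is $\lambda$-small. It is $(\mathbf s,\gamma)$-transversal, with $S_\pi$ the set of coordinates of $z_{\pi(1)}$. Apply Theorem \ref{thm:main2} with $f_0=\mathrm{Id}$, with $h$ small in $C^r$, and with $\Phi=z_1-z_2$.
\end{proof}

\begin{remark}\label{rem:loss}
One cannot take $R=r$, even when both sets have dimension $d$. Let $A$ be a compact null set of dimension $d$. Let $B$ be a compact set of positive measure that avoids $P(A)$ for every polynomial map $P$ with rational coefficients. Given a $C^r$ diffeomorphism $f$ and $y\in\R^d$, choose such a $P$ that is $C^r$-close to $f^{-1}\circ(f-y)$ near $A$. Then $g=f\circ P\circ f^{-1}+y$ is $C^r$-close to the identity near $f(A)$, and $g(f(A))$ misses $f(B)+y$. A cut-off makes $g$ close to the identity everywhere.
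\end{remark}

\section{Random perturbations}\label{sec:rand}

\subsection{The random map}

Put $\lambda_j=\lambda$ if $\lambda<\infty$, and $\lambda_j=j+1$ if $\lambda=\infty$. Define
\[
r_1=\tfrac12,\qquad w_j=r_j^{\lambda_j},\qquad r_{j+1}=w_j^{\lambda_j},\qquad\eta_j=2^{-j}.
\]
The $j$-th layer of the perturbation will have amplitude $w_j$ and will act on cubes of side $r_j$. Note that $r_{j+1}\le r_j^4$, so any positive power of $r_j$ is eventually smaller than $\eta_j$.

Let $\theta_j$ be independent and uniformly distributed in $[0,1)^d$. The \emph{cubes of generation $j$} are the sets $r_j(\theta_j+v+[0,1)^d)$, $v\in\Z^d$. Such a cube $Q$ has a centre $c_Q$ and a \emph{core}, which is the concentric closed cube of side $(1-\eta_j)r_j$. Fix a smooth function $0\le\chi_Q\le1$, equal to $1$ on the core and supported in the interior of $Q$, with $\|\chi_Q\|_{C^l}\le C_l(\eta_jr_j)^{-l}$. Within a generation these functions are translates of one another.

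To each cube attach a pair $\omega_Q=(a_Q,A_Q)\in\R^d\times\R^{d\times d}$. All the entries are independent of each other and of the $\theta_j$, with density $(1-|t|)_+$. We set
\[
h_j(x)=w_j\sum_{Q\text{ of generation }j}\chi_Q(x)\bigl(a_Q+A_Q(x-c_Q)\bigr),\qquad h=\sum_{j\ge j_*}h_j .
\]
We have $\|h_j\|_{C^l}\le C_lw_j(\eta_jr_j)^{-l}$, which is summable for $l<\lambda$. Taking the starting index $j_*$ large makes $h$ as small as required. We write $f_j=f_0+\sum_{j_*\le l\le j}h_l$. There is a constant $\Lambda$ such that $\sum_{l>j}\|h_l\|\le\Lambda w_{j+1}/k$ for all $j$.

\subsection{Cells and blocks}

From now on we work in the setting of Theorem \ref{thm:main2}. We may replace each $\mu_i$ by its normalized restriction to a compact set of positive measure, since this only shrinks $X$. The measures have no atoms, so we may assume that the $X_i$ are pairwise disjoint.

A given point lies outside the cores of generation $j$ with probability at most $d\eta_j$. By Borel--Cantelli and Fubini, for almost every $(\theta_j)$, $\mu_i$-almost every point lies in a core of every large generation. We fix such a sequence $(\theta_j)$. Restricting the measures again, we may assume that the following holds for all large $j$:
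\begin{itemize}
\item every $X_i$ is contained in the union of the cores of generation $j$;
\item no cube of generation $j$ meets two of the $X_i$;
\item $\sqrt d\,r_j\le1$, $\sqrt d\,r_{j+1}<\eta_jr_j$ and $\lambda_j\ge\lambda_0$.
\end{itemize}

If $\ff(X)\subset U$, then for all large $J$
\begin{equation}\label{eq:margin}
B(\ff_J(x),\Lambda w_{J+1})\subset U\quad\text{for all }x\in X .
\end{equation}
So it is enough to fix a large $J$, to condition on the layers up to $J$, and to prove the conclusion almost surely under the assumption \eqref{eq:margin}. Then $\ff(x)$ and $\ff_j(x)$, for $j\ge J$ and $x\in X$, lie in $U$ for all values of the remaining variables.

Let $\cF_j$ be the $\sigma$-algebra generated by the $\omega_Q$ of generation at most $j$. Conditional expectation given $\cF_j$ always means integration over the later variables. Constants no longer depend on $j$, $x$, $\Phi$, $y$ or the $\omega_Q$.

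For $j\ge J$, a \emph{cell} of generation $j$ is a non-empty set $X_i\cap Q$. We identify it with the cube $Q$. Distinct cores are at distance at least $\eta_jr_j$, so each cell of generation $j+1$ lies in a cell of generation $j$. A \emph{block} of generation $j$ is a product of $k$ cells of that generation, one in each $X_i$, called its \emph{factors}. There are at most $Cr_j^{-dk}$ blocks, and they partition $X$. We write $\ch(P)$ for the set of blocks of the next generation contained in a block $P$, and $\mu=\mu_1\times\dots\times\mu_k$.

On a cell $Q$ of generation $j$ the layer $h_j$ is affine: $h_j(x)=w_j(a_Q+A_Q(x-c_Q))$.

\subsection{Some properties of the perturbed configurations}

\begin{lemma}\label{lem:dens}
Let $j\ge J$, $x\in X$ and $\Phi\in\cK$. Given $\cF_j$, the random variable $\Phi(\ff(x))$ has a continuous density $y\mapsto p_j(x,\Phi,y)$. It depends on the first $j$ layers only through $\ff_j(x)$, and it satisfies:
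\begin{itemize}
\item[(i)] $p_j\le Cw_{j+1}^{-m}$, and $p_j=0$ unless $|y|\le M$ and $|\Phi(\ff_j(x))-y|\le Cw_{j+1}$;
\item[(ii)] $\bE[p_{j+1}(x,\Phi,y)\mid\cF_j]=p_j(x,\Phi,y)$;
\item[(iii)] if $\|\Phi-\Phi'\|+|y-y'|\le\delta\le1$, then $|p_j(x,\Phi,y)-p_j(x,\Phi',y')|\le Cw_{j+1}^{-m-1}\delta^{1/(m+2)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $S=S_\pi$ for any $\pi$. Condition on all variables except $m$ of them: the entries that correspond to $S$ of the vectors $a_Q$, where $Q$ runs over the cells of generation $j+1$ containing $x_1,\dots,x_k$. Then $\ff(x)$ moves in a slice $O$ of $U$ parallel to the coordinates in $S$. Its density $q$ has compact support in $O$, is bounded by $w_{j+1}^{-m}$, and has Lipschitz constant at most $Cw_{j+1}^{-m-1}$.

By (T1), $G=\Phi|_O$ is a $C^2$ diffeomorphism onto an open set, with $\|DG^{-1}\|\le M$. The density of $\Phi(\ff(x))$ is $(q/|\det DG|)\circ G^{-1}$, extended by zero. It is bounded by $Cw_{j+1}^{-m}$ and has Lipschitz constant at most $Cw_{j+1}^{-m-1}$ on $\R^m$. Averaging over the other later variables preserves these bounds and defines $p_j$. The statement on the support follows from $|\ff(x)-\ff_j(x)|\le\Lambda w_{j+1}$. Both sides of (ii) are continuous densities of the same law, so they agree.

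For (iii), let $\psi$ be a Lipschitz probability density supported in the unit ball, and put $\psi_t=t^{-m}\psi(\cdot/t)$. By the Lipschitz bound, $p_j(x,\Phi,y)$ differs from $\bE[\psi_t(\Phi(\ff(x))-y)\mid\cF_j]$ by at most $Ctw_{j+1}^{-m-1}$. This expectation changes by at most $Ct^{-m-1}\delta$ when $(\Phi,y)$ is replaced by $(\Phi',y')$. Take $t=\delta^{1/(m+2)}$.
\end{proof}

Let $x,x'\in X$ with $x_i\ne x_i'$ for all $i$. Choose a permutation $\pi$, by some fixed measurable rule, so that $|x_{\pi(l)}-x'_{\pi(l)}|$ is non-increasing in $l$. Put
\[
L(x,x')=\prod_{i=1}^k|x_i-x_i'|^{-m_i^\pi}.
\]
This is defined $\mu\times\mu$-almost everywhere. The next two lemmas play the role of Marstrand's theorem.

\begin{lemma}\label{lem:pair}
Let $j>J$, and let $x,x'$ lie in the same block of generation $j$. Then, for all $\Phi$ and $y$,
\[
\bE\bigl[p_{j+1}(x,\Phi,y)\,p_{j+1}(x',\Phi,y)\mid\cF_{j-1}\bigr]\le Cw_j^{-2m}L(x,x').
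\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dens}(i), the left side is at most $Cw_{j+2}^{-2m}$ times the conditional probability of the event that both $\Phi(\ff_{j+1}(x))$ and $\Phi(\ff_{j+1}(x'))$ lie in $B(y,Cw_{j+2})$.

For a coordinate $(i,b)\in S_\pi$, let $u_{ib}$ and $u'_{ib}$ be the $b$-th components of $h_j(x_i)$ and $h_j(x_i')$. They depend only on the $b$-th row of $(a_Q,A_Q)$, where $Q$ is the cell containing $x_i$ and $x_i'$. Choose $c$ with $|(x_i-x_i')_c|\ge|x_i-x_i'|/\sqrt d$. With the other entries of the row fixed, the map $((a_Q)_b,(A_Q)_{bc})\mapsto(u_{ib},u'_{ib})$ is affine, and its determinant has modulus $w_j^2|(x_i-x_i')_c|$. So $(u_{ib},u'_{ib})$ has density at most $\sqrt d\,w_j^{-2}|x_i-x_i'|^{-1}$. Different coordinates use different rows. Hence the pair of vectors $(u,u')\in\R^{2m}$ has density at most $Cw_j^{-2m}L(x,x')$.

Now condition on the layer $j+1$ and on all other rows of the layer $j$. By (T1), our event confines each of $u$ and $u'$ to a set of diameter at most $Cw_{j+2}$. Its probability is therefore at most $Cw_{j+2}^{2m}w_j^{-2m}L(x,x')$.
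\end{proof}

\begin{lemma}\label{lem:energy}
For $0<\delta\le1$, let $\Gamma_\delta$ be the set of pairs $(x,x')$ with $\max_i|x_i-x_i'|\le1$ and $\min_i|x_i-x_i'|\le\delta$. Then $\int_{\Gamma_\delta}L\,d(\mu\times\mu)\le C\delta^{\gamma/2}$.
\end{lemma}

\begin{proof}
Fix $\pi$ and integers $0\le t_1\le\dots\le t_k$. Consider the pairs with permutation $\pi$ that satisfy $2^{-t_l-1}<|x_{\pi(l)}-x'_{\pi(l)}|\le2^{-t_l}$ for all $l$. By the Frostman condition, they contribute at most $C2^{-\sum t_lc_l}$, where $c_l=s_{\pi(l)}-m^\pi_{\pi(l)}$. With $t_0=0$, condition (T2) gives
\[
\sum_lt_lc_l=\sum_l(t_l-t_{l-1})\sum_{n\ge l}c_n\ge\gamma t_k .
\]
Only indices with $2^{-t_k-1}<\delta$ occur. The integral is thus at most $C\sum(t+1)^{k-1}2^{-\gamma t}$, summed over $2^{-t-1}<\delta$, and this is at most $C\delta^{\gamma/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof}

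\subsection{The truncated density}

Put $\tau_j=r_j^{\gamma/4}$. Let $P$ be a block of generation $j$, and let $a=(a_{P'})_{P'\in\ch(P)}$ be a family of non-negative numbers. The \emph{load} $a(Q)$ of a cell $Q$ of generation $j+1$ is the sum of the $a_{P'}$ over the blocks $P'$ having $Q$ as a factor. We define
\[
\cM(a)=\max\Bigl\{\sum_{P'}b_{P'}:\ 0\le b\le a,\ \ b(Q)\le\tau_{j+1}\text{ for all }Q\Bigr\}.
\]

\begin{lemma}\label{lem:M}
We have $0\le\cM(a)\le\sum a_{P'}$ and $|\cM(a)-\cM(a')|\le\sum|a_{P'}-a'_{P'}|$. Moreover,
\begin{equation}\label{eq:over}
\sum_{P'}a_{P'}-\cM(a)\le\tau_{j+1}^{-1}\sum_Qa(Q)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is clear. If $b$ is admissible for $a$, then $\min(b,a')$ is admissible for $a'$, which gives the second. For \eqref{eq:over}, call $Q$ overloaded if $a(Q)>\tau_{j+1}$. Put $b_{P'}=0$ if $P'$ has an overloaded factor, and $b_{P'}=a_{P'}$ otherwise. Then $b$ is admissible, and the mass removed is at most the sum of the loads of the overloaded cells.
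\end{proof}

For $(\Phi,y)\in\cK\times\R^m$ and a block $P$ of generation $j\ge J$, put
\[
D_j(P)=\int_Pp_j(x,\Phi,y)\,d\mu(x),\qquad
V_j(P)=\bE\Bigl[\cM\bigl((D_{j+1}(P'))_{P'\in\ch(P)}\bigr)\Bigm|\cF_j\Bigr].
\]
The \emph{truncated density} is the sum over all blocks of generation $j$:
\[
T_j(\Phi,y)=\sum_PV_j(P).
\]
Lemmas \ref{lem:dens} and \ref{lem:M} give the following properties.
\begin{itemize}
\item[(P1)] $0\le V_j(P)\le D_j(P)$. In particular, $T_j(\Phi,y)=0$ for $|y|>M$.
\item[(P2)] For $j>J$, given $\cF_{j-1}$, the number $V_j(P)$ depends only on the variables $\omega_Q$ of the $k$ factors of $P$.
\item[(P3)] If $\|\Phi-\Phi'\|+|y-y'|\le\delta_j:=w_{j+2}^{(m+2)^2}$, then $|T_j(\Phi,y)-T_j(\Phi',y')|\le Cw_{j+2}$.
\end{itemize}

Choose a $\delta_j/2$-dense subset of $\cK$ and a $\delta_j/2$-dense subset of $B(0,M)$, both of minimal size, and let $\cN_j$ be their product. We claim that, for large $j$,
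\begin{equation}\label{eq:net}
\log\#\cN_j\le r_j^{-\gamma/10}.
\end{equation}
If $\lambda<\infty$, then $\delta_j=r_j^{(m+2)^2\lambda^5}$, so $\delta_j^{-\kappa}=r_j^{-\gamma/20}$. If $\lambda=\infty$, then $\log(1/\delta_j)\le Cj^5\log(1/r_j)\le C(\log(1/r_j))^6$. In both cases \eqref{eq:net} follows because $\cK$ is $\lambda$-small.

\subsection{Conclusion of the proof}

The first proposition provides a starting point for each map. The second says that the truncated density can hardly decrease afterwards.

\begin{proposition}\label{prop:start}
There is $c_0>0$ such that, almost surely, for all large $j$ and all $\Phi\in\cK$ there is $y\in\R^m$ with $T_j(\Phi,y)\ge c_0$.
\end{proposition}

\begin{proposition}\label{prop:step}
There is $c_1>0$ such that, almost surely, for all large $j$ and all $(\Phi,y)\in\cK\times\R^m$,
\[
T_{j+1}(\Phi,y)\ge(1-\eta_j)T_j(\Phi,y)-c_1r_j .
\]
\end{proposition}

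Fix a realization for which both conclusions hold. Take $j$ so large that they apply to all generations from $j$ on, that the error in (P3) is at most $c_0/2$, and that
\[
\prod_{l\ge j}(1-\eta_l)\ge\frac12,\qquad c_1\sum_{l\ge j}r_l<\frac{c_0}4 .
\]
Put $\ve=\delta_j/2$. Given $\Phi\in\cK$, choose $y$ with $T_j(\Phi,y)\ge c_0$. Let $\Psi\in\cK$ and $y'$ satisfy $\|\Psi-\Phi\|\le\ve$ and $|y'-y|\le\ve$. Then $T_j(\Psi,y')\ge c_0/2$, and Proposition \ref{prop:step} gives $T_l(\Psi,y')>0$ for every $l\ge j$.

By (P1), for each such $l$ there is $x\in X$ with $p_l(x,\Psi,y')>0$. By Lemma \ref{lem:dens}(i), $y'$ is then within $Cw_{l+1}$ of the compact set $\Psi(\ff(X))$. Letting $l\to\infty$ gives $y'\in\Psi(\ff(X))$. This proves Theorem \ref{thm:main2}. \qed

\section{Proof of Proposition \ref{prop:start}}\label{sec:start}

We first show that the truncation removes very little on average. The estimate holds for every value of the earlier layers, and it will be used again in the next section.

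\begin{lemma}\label{lem:loss}
For all large $j$ and all $(\Phi,y)$,
\[
\bE\Bigl[\sum_P\bigl(D_j(P)-V_j(P)\bigr)\Bigm|\cF_{j-1}\Bigr]\le w_j ,
\]
where the sum is over the blocks of generation $j$.
\end{lemma}

\begin{proof}
For each $P$, let $a^P=(D_{j+1}(P'))_{P'\in\ch(P)}$. By Lemma \ref{lem:dens}(ii) and \eqref{eq:over},
\[
D_j(P)-V_j(P)\le\tau_{j+1}^{-1}\,\bE\Bigl[\sum_Qa^P(Q)^2\Bigm|\cF_j\Bigr].
\]
For a cell $Q\subset X_i$, the load $a^P(Q)$ is the integral of $p_{j+1}$ over $\{x\in P:x_i\in Q\}$. Hence
\[
\sum_P\sum_Qa^P(Q)^2\le k\int_\Gamma p_{j+1}(x,\Phi,y)\,p_{j+1}(x',\Phi,y)\,d\mu(x)\,d\mu(x'),
\]
where $\Gamma$ is the set of pairs that lie in the same block of generation $j$ and satisfy $\min_i|x_i-x_i'|\le\sqrt d\,r_{j+1}$. By Lemmas \ref{lem:pair} and \ref{lem:energy}, the expectation in the statement is at most
\[
C\tau_{j+1}^{-1}w_j^{-2m}r_{j+1}^{\gamma/2}=Cw_j^{\lambda_j\gamma/4-2m}.
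\]
The exponent is at least $2$, because $\lambda_j\ge\lambda_0$.
\end{proof}

For $\Phi\in\cK$, put $I_j(\Phi)=\int T_j(\Phi,y)\,dy$. Since $p_j$ is a probability density, $\int D_j(P)\,dy=\mu(P)$. Integrating Lemma \ref{lem:loss} over $B(0,M)$, we get, for large $j$,
\[
\bE[I_j(\Phi)\mid\cF_{j-1}]\ge1-Cw_j\ge\tfrac34 .
\]

Condition on $\cF_{j-1}$. The term of $I_j(\Phi)$ that comes from a block $P$ lies in $[0,\mu(P)]$. By (P2), changing $\omega_Q$ for one cell $Q\subset X_i$ changes $I_j(\Phi)$ by at most $\mu_i(Q)$. Moreover,
\[
\sum_{i}\sum_{Q\subset X_i}\mu_i(Q)^2\le C\sum_ir_j^{s_i}\le Cr_j^\gamma .
\]
Inequality \eqref{eq:mcd} therefore gives $\bP(I_j(\Phi)\le1/2)\le\exp(-r_j^{-\gamma}/C)$.

By \eqref{eq:net}, these probabilities have a finite sum over all large $j$ and all maps $\Phi$ occurring in $\cN_j$. By Borel--Cantelli and (P3), almost surely $I_j(\Phi)\ge1/4$ for all large $j$ and all $\Phi\in\cK$. The function $T_j(\Phi,\cdot)$ is continuous and supported in $B(0,M)$. So its maximum is at least $c_0=1/(4\operatorname{Leb}B(0,M))$. \qed

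\section{Proof of Proposition \ref{prop:step}}\label{sec:step}

The bound on the loads makes $\cM$ concentrated, however large the individual entries are.

\begin{lemma}\label{lem:conc}
Let $P$ be a block of generation $j$. Suppose that each $a_{P'}\ge0$, $P'\in\ch(P)$, is a function of the variables $\omega_Q$ of the factors of $P'$ only. Then
\[
\bP\Bigl(\cM(a)\le(1-\eta_j)\,\bE\cM(a)-\tau_{j+1}^{1/2}\Bigr)\le\exp\Bigl(-\frac{\eta_j\tau_{j+1}^{-1/2}}{3k}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\tau=\tau_{j+1}$ and $\eta=\eta_j$. Let $a^{(Q)}$ be obtained from $a$ by setting to zero the entries of the blocks that have $Q$ as a factor. Put $Z=\cM(a)/\tau$ and $Z_Q=\cM(a^{(Q)})/\tau$. Then $Z_Q$ does not depend on $\omega_Q$.

Let $b$ attain the maximum defining $\cM(a)$. Then $b^{(Q)}$ is admissible for $a^{(Q)}$, so
\[
0\le Z-Z_Q\le b(Q)/\tau\le1 .
\]
Every block has $k$ factors, so $\sum_Q(Z-Z_Q)\le\sum_Qb(Q)/\tau=kZ$. Thus $Z$ is self-bounding.

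Apply \eqref{eq:mr} with $t=\eta\,\bE Z+\tau^{-1/2}$. Since $2k\,\bE Z+2t/3\le3kt/\eta$, the probability is at most $\exp(-\eta t/3k)$.
\end{proof}

Fix a large $j$ and a pair $(\Phi,y)$, and condition on $\cF_j$. For each block $P$ of generation $j$, put
\[
Z_P=\cM\bigl((V_{j+1}(P'))_{P'\in\ch(P)}\bigr).
\]
By Lemma \ref{lem:M}, $T_{j+1}\ge\sum_PZ_P$. The same lemma and (P1) give
\[
Z_P\ge\cM\bigl((D_{j+1}(P'))_{P'\in\ch(P)}\bigr)-\sum_{P'\in\ch(P)}\bigl(D_{j+1}(P')-V_{j+1}(P')\bigr).
\]
The conditional expectation of the first term on the right is $V_j(P)$. Summing over $P$ and applying Lemma \ref{lem:loss} to the generation $j+1$, we obtain
\[
\sum_P\bE[Z_P\mid\cF_j]\ge T_j-w_{j+1}.
\]

By (P2), Lemma \ref{lem:conc} applies to each $Z_P$. There are at most $Cr_j^{-dk}$ blocks. Hence, outside an event of probability at most
\begin{equation}\label{eq:fail}
Cr_j^{-dk}\exp\Bigl(-\frac{2^{-j}r_{j+1}^{-\gamma/8}}{3k}\Bigr),
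\end{equation}
we have
\[
T_{j+1}\ge(1-\eta_j)T_j-w_{j+1}-Cr_j^{-dk}r_{j+1}^{\gamma/8}\ge(1-\eta_j)T_j-Cr_j .
\]
In the last step we used $r_{j+1}=r_j^{\lambda_j^2}$ and $\lambda_j^2\gamma/8\ge dk+1$.

By \eqref{eq:net}, the net $\cN_{j+1}$ has at most $\exp(r_{j+1}^{-\gamma/10})$ elements. The product of this number with \eqref{eq:fail} is summable in $j$. So, almost surely, for all large $j$ the last inequality holds at every point of $\cN_{j+1}$. Since $\delta_{j+1}\le\delta_j$, property (P3) extends it to all of $\cK\times B(0,M)$, with an additional error $Cw_{j+2}\le Cr_j$. For $|y|>M$ both truncated densities vanish and there is nothing to prove. \qed

\end{document}
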